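# Computing the gamma function in $n^{4/3+o(1)}$ and the zeta function in $n^{5/3+o(1)}$ bit operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\Gamma(z)$ can be computed to $n$ bits at an arbitrary complex point in $n^{4/3+o(1)}$ bit operations. The previous exponent, $3/2$, dates from 1987. We also show that the Riemann and Hurwitz zeta functions and Dirichlet $L$-functions can be computed at arbitrary complex points in $n^{5/3+o(1)}$ bit operations. The previous exponent was $2$. Both results use an algorithm that evaluates an integer polynomial at high-precision points in time almost linear in the total size of the input and output.

## 1. Introduction

Computing the Bernoulli number $B_n$ amounts to computing a value of the zeta function at an integer to $O(n\log n)$ bits. Harvey [H] broke the quadratic barrier for this problem with an algorithm of cost $n^{4/3+o(1)}$. We consider the general question behind his result: how fast can $\zeta$, and its companion $\Gamma$, be evaluated to high precision?

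At a fixed algebraic argument, $n$ bits of $\Gamma$ can be computed in quasilinear time (see [J1]). Johansson [J2, J3] obtained $n^{3/2+o(1)}$ for $\zeta$ and Dirichlet $L$-functions at such arguments. These methods, like Harvey's, need the argument to have a short exact description.

At an arbitrary complex argument the bounds are as follows.

| Function | Best previous bound | This paper |
|---|---|---|
| $\Gamma(z)$ | $n^{3/2+o(1)}$ (P. Borwein [B]; see [J1]) | $n^{4/3+o(1)}$ |
| $\zeta(s)$, $\zeta(s,a)$, $L(s,\chi)$ | $n^{2+o(1)}$ (Euler–Maclaurin summation; see [J2]) | $n^{5/3+o(1)}$ |

Borwein and Borwein [BB] listed the exponent $3/2$ for both functions on compact regions, but gave no complete algorithm for $\zeta$. In November 2026, Johansson [J3, footnote 1] reported that every method known to him for $\zeta$ costs a further factor $n^{1/2}$.

All our algorithms are deterministic and run on a multitape Turing machine. To compute a number *to precision $n$* means to output an element of $\mathbb Z[i][1/2]$ within $2^{-n}$ of it. Complex inputs are supplied as binary approximations of whatever accuracy the algorithm requests.

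**Theorem A.** *Uniformly for $z$ in any fixed compact set containing no pole, $\Gamma(z)$ can be computed to precision $n$ in $n^{4/3+o(1)}$ bit operations.*

**Theorem B.** *Uniformly for $(s,a)$ in any fixed compact subset of $\{s\ne1,\ \operatorname{Re}a>0\}\subset\mathbb C^2$, the Hurwitz zeta function $\zeta(s,a)$ can be computed to precision $n$ in $n^{5/3+o(1)}$ bit operations. The same holds for any fixed Dirichlet $L$-function on a compact set containing no pole.*

It follows that any fixed zero of $\zeta$ can be computed to $n$ bits in subquadratic time (Section 7). The proofs rest on two general results.

**Theorem C.** *Let $f\in\mathbb Z[i][x]$ have degree less than $D$ and coefficients of modulus less than $2^H$, where $H\ge1$ is an integer. Let $z_1,\dots,z_t$ lie in the closed unit disc. Then $f(z_1),\dots,f(z_t)$ can be computed to precision $n$ in*
$$\bigl(DH+t(n+H)\bigr)^{1+o(1)}$$
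*bit operations.*

In this bound the degree is not multiplied by the precision. For example, a polynomial of degree $n$ with coefficients $0,\pm1$ can be evaluated to $n$ bits in time $n^{1+o(1)}$.

**Theorem D.** *Fix positive integers $r,c$. Let $M(x)$ be an $r\times r$ matrix over $\mathbb Z[i][x]$, of degree at most $c$, with coefficients of modulus at most $n^c$. For $|z|\le n^c$ and $N\le n$, the product*
$$M(z+N-1)\cdots M(z+1)M(z)$$
*can be computed to precision $n$ in $n^{4/3+o(1)}$ bit operations.*

The classical baby-step giant-step method for such products costs $n^{3/2+o(1)}$.

**Sources of the ideas.** Theorem C adapts the modular composition method of Kedlaya and Umans [KU]. A numerical version of their multivariate evaluation algorithm appears in [G+], where every coefficient is charged at full precision. Theorem D follows Harvey's strategy of sharing one polynomial of about $n^{4/3}$ bits among many evaluations.

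For Theorem B we use an unbalanced approximate functional equation. Its cutoff is the one in Fischer's Zetafast algorithm [F] and does not depend on $s$. This makes the terms on one side cheap, by the bit-burst method of the Chudnovskys [CC]. We put the terms on the other side into the form required by Theorem D.

**Limitations.** We do not improve Harvey's exponent for $B_n$ itself, and we do not reach the exponent $3/2$ listed in [BB] for $\zeta$. Our $n^{o(1)}$ factors have the form $\exp(O(\sqrt{\log n}\,\log\log n))$, and we make no claim of practicality.

## 2. Conventions

Write $\widetilde O(n)$ for $O(n\log^{O(1)}n)$, and $(x)_j=x(x+1)\cdots(x+j-1)$. Complex powers take their principal values. We call elements of $\mathbb Z[i][1/2]$ *dyadic*. We always assume that $n$ is sufficiently large.

We use the following standard facts [GG, BZ].

* Integer multiplication and division, and multiplication of densely stored integer polynomials, take $\widetilde O(b)$ operations on data of $b$ bits. So do reduction of an integer modulo a list of primes and Chinese remaindering.
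* A product of $N$ integer matrices of fixed dimension with $b$-bit entries takes $\widetilde O(Nb)$ operations, using a product tree.
* Merge sort orders equal-length records of total length $b$ in $\widetilde O(b)$ operations. We use sorting for all array rearrangements and batches of table lookups.
* The primes up to $P$ can be listed in $\widetilde O(P)$ operations.
* The number $\pi$, the values $e^x$ for $|x|=\widetilde O(n)$, and the logarithms of nonzero dyadic numbers of $\widetilde O(n)$ bits can be computed to precision $\widetilde O(n)$ in $\widetilde O(n)$ operations.

## 3. Polynomial evaluation

The following lemma uses the two rounds of Chinese remaindering from [KU].

**Lemma 1.** *Let $d\ge2$ and $v,W,t\ge1$, and put $R=vd\log_2(vdW)$. Let $G\in\mathbb Z[X_1,\dots,X_v]$ have degree less than $d$ in each variable and coefficients in $\{0,\pm1\}$. Suppose we are given $t$ points of $(2^{-W}\mathbb Z[i])^v$ whose coordinates have modulus at most $2$. The exact values of $G$ at these points can be computed in*
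$$O\Bigl(\bigl((c_0R)^v+tW\bigr)(R\log_2 2t)^{c_0}\Bigr)$$
*bit operations, where $c_0$ is an absolute constant.*

*Proof.* **First round.** Put $V=vd(W+2)$. For each given point $\xi$, the number $Y=2^{Wvd}G(\xi)$ is a Gaussian integer, and
$$|Y|\le 2^{Wvd}d^v2^{vd}\le2^V.$$
By the prime number theorem for progressions, there is $P_1=O(V)$ such that the primes $p\equiv1\pmod4$ up to $P_1$ have product greater than $2^{V+1}$.

By listing and sorting the sums of two squares up to $P_1$, write each such prime as $p=x^2+y^2$. Then $x/y$ is a square root of $-1$ modulo $p$. This gives two ring homomorphisms
$$\phi_p^{\pm}:\mathbb Z[i][1/2]\to\mathbb F_p,\qquad i\mapsto\pm x/y.$$
Apply all these homomorphisms to all the points, and lift the images to integer vectors $\eta\in[0,P_1)^v$. There are $O(tV)$ such vectors.

If $\eta$ lifts $\phi_p^\pm(\xi)$, then $G(\eta)\bmod p=\phi_p^\pm(G(\xi))$. The two signs together determine the real and imaginary parts of $Y$ modulo $p$. Chinese remaindering therefore recovers each $Y$ from the integers $G(\eta)$. Apart from computing these integers, the round costs $\widetilde O(tvV)$.

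**Second round.** We have $|G(\eta)|\le d^vP_1^{vd}\le P_1^{2vd}$. Choose $P_2\ge d$, with $P_2=O(vd\log P_1)=O(R)$, such that the product of all primes $q\le P_2$ exceeds $2P_1^{2vd}$.

For each such $q$, tabulate $G$ on all of $\mathbb F_q^v$ by substituting one variable at a time. Each of the $v$ stages produces an array of at most $P_2^v$ entries. Each entry is obtained by Horner's rule from $d$ entries of the preceding array.

Reduce all the vectors $\eta$ modulo $q$, and look up their values by sorting them together with the table. Finally, recover the integers $G(\eta)$ by Chinese remaindering. Summed over $q$, this round costs
$$(P_2^v+tV)\,(P_2\log (tV))^{O(1)}.$$
Since $V=O(RW)$ and $\log V=O(R)$, the lemma follows. ∎

**Proof of Theorem C.** Treating the real and imaginary parts of the coefficients separately, we may assume $f\in\mathbb Z[x]$. Put
$$S=DH+t(n+H),\qquad d=2^{\lceil\sqrt{\log_2S}\,\rceil}.$$
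Let $v_1,v_2$ be the least positive integers with $d^{v_1}\ge D$ and $d^{v_2}\ge H$. Then $v=v_1+v_2$ satisfies $v=O(\sqrt{\log S})$ and $d^v\le d^2DH$.

The binary expansions of the coefficients give
$$f(x)=2^{H-1}\sum_{k<D}\sum_{h<H}\epsilon_{k,h}\,x^k2^{-h},\qquad \epsilon_{k,h}\in\{0,\pm1\}.$$
Write $k=\sum k_jd^j$ and $h=\sum h_jd^j$ in base $d$, and define
$$G=\sum_{k,h}\epsilon_{k,h}\prod_{j<v_1}X_j^{k_j}\prod_{j<v_2}Y_j^{h_j}.$$
Then
$$f(z)=2^{H-1}G\bigl(z,z^d,\dots,z^{d^{v_1-1}};\ 2^{-1},2^{-d},\dots,2^{-d^{v_2-1}}\bigr).\tag{1}$$

For each input point $z$, approximate the arguments in (1) by elements of $2^{-W}\mathbb Z[i]$, with error at most $\delta=2^{1-W}$. This takes $O(\log S)$ squarings with $O(\log S)$ guard bits.

The exact arguments have modulus at most $1$. Provided $vd\delta\le1$, the approximation changes each monomial by at most $(1+\delta)^{vd}-1\le2vd\delta$. It therefore changes (1) by at most $2^HDHvd\,\delta$. A choice $W=n+H+O(\log S)$ makes this at most $2^{-n}$.

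Now apply Lemma 1. Here $R=O(d\log^2S)$, so
$$(c_0R)^v\le d^2DH(\log S)^{O(v)}.$$
Also $tW=O(S\log S)$. The total cost is $S\exp(O(\sqrt{\log S}\,\log\log S))$. ∎

## 4. Matrix products and the gamma function

**Proof of Theorem D.** Put $L=\lceil n^{2/3}\rceil$ and write $N=tL+L'$ with $0\le L'<L$. Then $t\le n^{1/3}$. Let $R$ be the least power of two with $R\ge n^c+n$, and define
$$U_\ell(x)=M(Rx+\ell-1)\cdots M(Rx+1)M(Rx).$$

Give a polynomial matrix the norm obtained by adding the moduli of all its coefficients. This norm is submultiplicative, and for $\ell\le L$ each factor of $U_\ell$ has norm $n^{O(1)}$. Hence $U_L$ and $U_{L'}$ have degree $O(L)$ and norm at most $B=2^{O(L\log n)}$. Product trees compute them exactly in $\widetilde O(L^2)$ operations.

The required product is
$$U_{L'}\!\left(\frac{z+tL}{R}\right)U_L\!\left(\frac{z+(t-1)L}{R}\right)\cdots U_L\!\left(\frac zR\right).$$
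All the arguments lie in the unit disc, so each factor has norm at most $B$. Errors of norm at most $\delta\le1$ in the factors, and in the rounding after each multiplication, produce a total error of at most
$$O\bigl((t+1)(B+1)^{t+1}\delta\bigr)=2^{O(n\log n)}\delta.$$
Working precision $O(n\log n)$ therefore suffices.

By Theorem C, applied to each entry, evaluating all the factors costs $(L^2+(t+1)n)^{1+o(1)}$. Multiplying them costs $\widetilde O((t+1)n)$. Both costs are at most $n^{4/3+o(1)}$. ∎

We use Theorem D in the following form.

**Lemma 2.** *Let $\alpha,\beta\in\mathbb Z[i][x]$ have degree at most $1$ and coefficients of modulus $n^{O(1)}$. Let $|z|=n^{O(1)}$ and $N=\widetilde O(n)$. Suppose that $\Pi=\prod_{l<N}\beta(z+l)$ satisfies $|\Pi|\ge2^{-\widetilde O(n)}$. Then*
$$T=\sum_{j<N}\ \prod_{l<j}\frac{\alpha(z+l)}{\beta(z+l)}$$
*can be computed to any precision $\widetilde O(n)$ in $n^{4/3+o(1)}$ bit operations.*

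*Proof.* Let
$$M(x)=\begin{pmatrix}\alpha(x)&0\\ \beta(x)&\beta(x)\end{pmatrix}.$$
By induction on $N$, the bottom row of $M(z+N-1)\cdots M(z)$ is $(\Pi T,\Pi)$. Both $|\Pi T|$ and $|\Pi|^{-1}$ are at most $2^{\widetilde O(n)}$. It suffices to compute this row to precision $\widetilde O(n)$ and divide. Apply Theorem D with $n$ replaced by a suitable $\widetilde O(n)$. ∎

**Proof of Theorem A.** Since $\Gamma$ is Lipschitz near the compact set, we may round $z$ to $2n$ binary places. Using $\Gamma(z+1)=z\Gamma(z)$ a bounded number of times, we may assume $1\le\operatorname{Re}z\le2$. These steps increase the required precision by $O(1)$.

Splitting Euler's integral at $n$ and integrating by parts gives
$$\Gamma(z)=\frac{n^ze^{-n}}{z}\sum_{j\ge0}\frac{n^j}{(z+1)_j}+\int_n^\infty u^{z-1}e^{-u}\,du.$$
The integral has modulus at most $(n+1)e^{-n}=o(2^{-n})$. For $j\ge6n$,
$$\left|\frac{n^j}{(z+1)_j}\right|\le\frac{n^j}{j!}\le\left(\frac{en}{j}\right)^j\le2^{-j}.$$
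We may thus discard the integral and truncate the sum at $N=6n$. Lemma 2 computes the truncated sum, with $\alpha(x)=n$ and $\beta(x)=x+1$. The prefactor is elementary. ∎

## 5. An unbalanced approximate functional equation

Let $A\ge2$ and $\Lambda\ge1$ be integers. Put
$$b=1-s,\qquad w=A+b,\qquad \mathbf e(x)=e^{2\pi ix},$$
and define
$$Q_A(y)=e^{-y}\sum_{j<A}\frac{y^j}{j!},\qquad J_m=\int_0^\Lambda u^{A-1}(u+im)^{-w}\,du\quad(m\in\mathbb Z\setminus\{0\}).$$

**Lemma 3.** *For $0<a\le1$, $\operatorname{Re}s<A$ and $s\ne1$,*
$$\zeta(s,a)=\sum_{k\ge0}\frac{Q_A(2\pi\Lambda(k+a))}{(k+a)^s}+\frac{\Gamma(w)}{(2\pi)^b\,\Gamma(A)}\left(-\frac{\Lambda^{-b}}b+\sum_{m\ne0}\mathbf e(ma)J_m\right).\tag{2}$$

*Proof.* First suppose $1<\operatorname{Re}s<A$. Since $Q_A'(y)=-y^{A-1}e^{-y}/\Gamma(A)$, we have
$$1-Q_A(2\pi\Lambda x)=\frac{x^A}{\Gamma(A)}\int_0^{2\pi\Lambda}\tau^{A-1}e^{-\tau x}\,d\tau.$$
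By absolute convergence, $\zeta(s,a)$ minus the first sum in (2) equals
$$\frac1{\Gamma(A)}\int_0^{2\pi\Lambda}\tau^{A-1}\sum_{k\ge0}(k+a)^{w-1}e^{-\tau(k+a)}\,d\tau.$$

As $\operatorname{Re}w>1$, Poisson summation applies to $x^{w-1}e^{-\tau x}\mathbf 1_{x>0}$. It gives Lipschitz's formula
$$\sum_{k\ge0}(k+a)^{w-1}e^{-\tau(k+a)}=\Gamma(w)\sum_{m\in\mathbb Z}\mathbf e(ma)(\tau+2\pi im)^{-w}.$$
The terms with $m\ne0$ are $O(|m|^{-\operatorname{Re}w})$ uniformly in $\tau$. The term $m=0$ contributes the integrable function $\tau^{s-2}$. Integrating termwise and setting $\tau=2\pi u$ proves (2) in the strip.

Both series in (2) converge locally uniformly for $\operatorname{Re}s<A$, so the identity extends by analytic continuation. ∎

To use Lemma 2, we need a series for $J_m$ whose term ratio depends on $b$ and the index $j$ only through $b+j$.

**Lemma 4.** *For $b\notin\mathbb Z$ and $m\in\mathbb Z$, let*
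$$T_m=\sum_{j\ge0}\frac{(b+A)_j}{(b+1)_j}\left(\frac{im}{\Lambda+im}\right)^j.$$
*For $m\ne0$,*
$$J_m=\frac{\Gamma(A)\Gamma(b)}{\Gamma(w)}(im)^{-b}-\frac{\Lambda^A}{b(\Lambda+im)^w}\,T_m.\tag{3}$$

*Proof.* Put $c=im$ and $y=c/(\Lambda+c)$, so that $|y|<1$. Suppose first that $\operatorname{Re}b>0$. Euler's beta integral gives
$$\int_0^\infty u^{A-1}(u+c)^{-w}\,du=\frac{\Gamma(A)\Gamma(b)}{\Gamma(w)}c^{-b}.$$
(This holds for positive $c$, and then for $c\notin(-\infty,0]$ by continuation.)

Let $I(b)=\int_\Lambda^\infty u^{A-1}(u+c)^{-A-b}\,du$. Integrating the identity
$$\frac d{du}\bigl(u^A(u+c)^{-w}\bigr)=-b\,u^{A-1}(u+c)^{-w}+wc\,u^{A-1}(u+c)^{-w-1}$$
from $\Lambda$ to $\infty$ gives
$$I(b)=\frac{\Lambda^A}{b(\Lambda+c)^w}+\frac{(b+A)c}{b}\,I(b+1).$$
Iterating $N$ times produces the first $N$ terms of $\Lambda^Ab^{-1}(\Lambda+c)^{-w}T_m$, with remainder
$$\frac{(b+A)_N}{(b)_N}\,c^NI(b+N).$$
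Since $|c/(u+c)|\le|y|$ for $u\ge\Lambda$, this remainder is $O(N^A|y|^N)$ as $N\to\infty$ with the other parameters fixed. It tends to zero, which proves (3) for $\operatorname{Re}b>0$.

The integral $J_m$ is entire in $b$, and $T_m$ converges locally uniformly on $\mathbb C\setminus\mathbb Z$. Analytic continuation completes the proof. ∎

Now fix an integer $C\ge1$ and a compact set $\mathcal A\subset\{\operatorname{Re}a>0\}$. Assume that
$$|s|\le C,\qquad|\operatorname{Im}s|\ge2^{-2n},\qquad a\in\mathcal A.\tag{4}$$
For an integer constant $\kappa$, set
$$A=\kappa n,\qquad\Lambda=\lceil n^{1/3}\rceil,\qquad K=\lceil A/\Lambda\rceil=O(n^{2/3}).$$
Let $Z(s,a)$ be the right side of (2), with the sums restricted to $k<K$ and $0<|m|\le2\Lambda$. By Lemma 4, and since $T_0=1$,
$$
\begin{aligned}
Z(s,a)={}&\sum_{k<K}\frac{Q_A(2\pi\Lambda(k+a))}{(k+a)^s}\\
&+\frac{\Gamma(b)}{(2\pi)^b}\left(\sum_{0<|m|\le2\Lambda}\frac{\mathbf e(ma)}{(im)^b}-\frac{(b+1)_{A-1}\Lambda^A}{(A-1)!}\sum_{|m|\le2\Lambda}\frac{\mathbf e(ma)\,T_m}{(\Lambda+im)^w}\right).
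\end{aligned}\tag{5}
$$

**Lemma 5.** *There is a constant $\kappa$, depending only on $\mathcal A$, such that for large $n$ the conditions (4) imply $|\zeta(s,a)-Z(s,a)|\le2^{-2n}$.*

*Proof.* The error $E(a)=\zeta(s,a)-Z(s,a)$ is holomorphic for $\operatorname{Re}a>0$. We first bound it for real $a\in[1/2,1]$, where Lemma 3 applies.

For $y\ge0$ we have
$$0\le Q_A(y)\le2^Ae^{-y}\sum_{j\ge0}\frac{(y/2)^j}{j!}=2^Ae^{-y/2}.$$
If $k\ge K$, then $\pi\Lambda k\ge2A+k$. The omitted terms in $k$ therefore contribute at most
$$2^Ae^{-2A}\sum_{k\ge1}(k+1)^Ce^{-k}=O(2^{-A}).$$
If $|m|>2\Lambda$, then
$$|J_m|\le e^{\pi C/2}\Lambda^A|m|^{-A-1+C}=O(\Lambda^{C+1}2^{-A}m^{-2}).$$
Also $|\Gamma(w)|/\Gamma(A)\le\Gamma(\operatorname{Re}w)/\Gamma(A)\le A^{O(1)}$. Hence, for large $n$,
$$|E(a)|\le A^{O(1)}2^{-A}\le2^{-A/2}\qquad(1/2\le a\le1).\tag{6}$$

Next take an open rectangle $\Omega$ that contains $\mathcal A\cup[1/2,1]$ and whose closure lies in the right half-plane. We bound the truncated form of (2) on $\Omega$, using three estimates.

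* For $\operatorname{Re}y\ge0$, we have $|Q_A(y)|\le e^{|y|-\operatorname{Re}y}\le e^{|\operatorname{Im}y|}$. So every cutoff value has modulus at most $e^{O(\Lambda)}$. The same bound holds for $\mathbf e(ma)$ when $|m|\le2\Lambda$.
* The integrand of $J_m$ is $(u/(u+im))^{A-1}(u+im)^{s-2}$. So $|J_m|\le\Lambda^{O(1)}$ for $0<|m|\le2\Lambda$.
* Both $1/|b|$ and $|\zeta(s,a)|$ are $O(2^{2n})$.

Thus $|E|\le2^{2n}A^{O(1)}e^{O(\Lambda)}\le2^{3n}$ on $\Omega$, for large $n$.

The classical two-constants theorem gives $\theta\in(0,1]$, depending only on $\Omega$ and $\mathcal A$, with the following property. A holomorphic function bounded by $B$ on $\Omega$, and by $\varepsilon\le B$ on $[1/2,1]$, is bounded by $\varepsilon^\theta B^{1-\theta}$ on $\mathcal A$. (Take $\theta$ to be the minimum on $\mathcal A$ of the harmonic measure of the segment.)

With (6), this gives $|E|\le2^{3n-\theta A/2}$ on $\mathcal A$. Any integer $\kappa\ge10/\theta$ suffices. ∎

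## 6. Computing the zeta function

We first show that the cutoff is cheap to evaluate. This is an instance of the bit-burst method [CC]. We include the proof because we need uniformity in $A$.

**Lemma 6.** *If $2\le A\le n$, $\operatorname{Re}y\ge1$ and $|y|\le n$, then $Q_A(y)$ can be computed to precision $n$ in $\widetilde O(n)$ bit operations.*

*Proof.* Put $\rho(x)=-Q_A'(x)=x^{A-1}e^{-x}/(A-1)!$. On the convex region $\{\operatorname{Re}x\ge1,\ |x|\le n\}$ we have $|\rho(x)|\le e^n$. We may therefore replace $y$ by a nearby dyadic point of this region with $O(n)$ binary places.

For $\nu\ge1$, let $y_\nu$ be obtained by truncating both coordinates of $y$ toward zero after $2^\nu$ binary places. These points lie in the region, and $y_\nu=y$ after $O(\log n)$ steps. Since $y_1$ has $O(\log n)$ bits, a product tree computes $\sum_{j<A}y_1^j/j!$ exactly in $\widetilde O(n)$ operations. This gives $Q_A(y_1)$.

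For one step, write $x=y_\nu$ and $h=y_{\nu+1}-y_\nu$, so that $|h|\le2^{-2^{\nu-1}}$. Let
$$g(u)=(1+u/x)^{A-1}e^{-u}=\sum_{j\ge0} g_ju^j.$$
Then
$$Q_A(x)-Q_A(x+h)=\rho(x)\sum_{j\ge0}\frac{g_jh^{j+1}}{j+1}.$$
Cauchy's estimate on $|u|=1$ gives $|g_j|\le2^{A+1}$. So $O(1+n/2^\nu)$ terms determine the right side to within $2^{-2n}$.

The equation $(x+u)g'=(A-1-x-u)g$ gives
$$x(j+1)g_{j+1}=(A-1-x-j)g_j-g_{j-1},\qquad g_0=1,\quad g_{-1}=0.$$
Thus $g_jh^j$, $g_{j-1}h^{j-1}$ and the partial sum are updated by a $3\times3$ matrix over $\mathbb Q(i)$ with entries of $O(2^\nu+\log n)$ bits. After clearing denominators, a product tree computes the truncated sum in $\widetilde O(n)$ operations. The factor $\rho(x)$ is computed within the same bound from exponentials and logarithms. Adding the $O(\log n)$ increments proves the lemma. ∎

**Proof of Theorem B.** Round $a$ and $\operatorname{Re}s$ to $2n$ binary places, and round $\operatorname{Im}s$ to an odd multiple of $2^{-2n}$. The function being computed is Lipschitz near the given compact set, so its value changes by $O(2^{-2n})$. For $\chi$ of modulus $q$, we then use
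$$L(s,\chi)=q^{-s}\sum_{r=1}^q\chi(r)\zeta(s,r/q).$$
It therefore suffices to compute $\zeta(s,a)$ with error $O(2^{-2n})$ under the conditions (4). By Lemma 5, it suffices to compute (5) to precision $2n$.

*The series $T_m$.* Let $|m|\le2\Lambda$. Among the numbers $b+1,b+2,\dots$, at most two have modulus less than $1$, and at most one has modulus less than $1/2$. All have modulus at least $2^{-2n}$. Hence
$$|(b+1)_j|\ge2^{-2n-1}\qquad(j\ge0).\tag{7}$$
It follows that the terms of $T_m$ with $j\le20A+C$ have modulus at most $2^{O(n\log n)}$. For $j\ge20A+C$, each term is obtained from the preceding one by a factor of modulus
$$\left|1+\frac{A-1}{b+1+j}\right|\left|\frac{im}{\Lambda+im}\right|\le\frac{21}{20}\cdot\frac2{\sqrt5}<0.95.$$
So $|T_m|\le2^{O(n\log n)}$, and $\widetilde O(n)$ terms suffice for any precision $\widetilde O(n)$. Apply Lemma 2 with
$$z=b,\qquad\alpha(x)=im(x+A),\qquad\beta(x)=(\Lambda+im)(x+1).$$
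Its hypothesis on $\Pi$ follows from (7). Each $T_m$ costs $n^{4/3+o(1)}$.

*The common factors.* Theorem D computes $(b+1)_{A-1}$. Theorem A computes $\Gamma(b)$ after a bounded number of shifts, which lose $O(n)$ bits by (4). At precision $\widetilde O(n)$, both cost $n^{4/3+o(1)}$.

*The remaining factors.* For $k<K$, the point $y=2\pi\Lambda(k+a)$ satisfies $\operatorname{Re}y\ge1$ and $|y|=O(n)$. Lemma 6, with $n$ replaced by a suitable $\widetilde O(n)$, computes $Q_A(y)$ in $\widetilde O(n)$ operations. The factorial and each power or exponential in (5) also cost $\widetilde O(n)$.

*Assembly.* When expanded, (5) is a sum of $O(n)$ products. Each product has a bounded number of factors, and each factor has modulus at most $2^{\widetilde O(n)}$. Precision $\widetilde O(n)$ for the factors is therefore enough. The total cost is
$$K\cdot\widetilde O(n)+\Lambda\cdot n^{4/3+o(1)}=n^{5/3+o(1)}.\qquad∎$$

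## 7. Consequences

**Corollary 7.** *The bounds of Theorems A and B hold for derivatives of any fixed order. Any fixed zero of the Riemann zeta function, or of a Dirichlet $L$-function, can be computed to precision $n$ in $n^{5/3+o(1)}$ bit operations.*

*Proof.* For fixed $j$, a $j$-th difference quotient with step $2^{-2n}$ approximates the $j$-th derivative with error $O(2^{-2n})$. It requires a bounded number of function values at precision $O(n)$.

A zero of multiplicity $\mu$ is a simple zero of the $(\mu-1)$-st derivative. Newton's iteration for that derivative, started from a fixed sufficiently good approximation, reaches precision $n$ in $O(\log n)$ steps at working precision $O(n)$. ∎

Theorem C also gives almost linear time for a class of power series, with no differential or functional equation assumed.

**Corollary 8.** *Let $F(q)=\sum c_kq^k$ have integer coefficients of polynomial growth, and suppose the first $N$ coefficients can be computed in $N^{1+o(1)}$ bit operations. Uniformly on compact subsets of $|q|<1$, the value $F(q)$ can be computed to precision $n$ in $n^{1+o(1)}$ bit operations.*

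*Proof.* Truncate after $D=O(n)$ terms, and apply Theorem C with $H=O(\log n)$ and $t=1$. ∎

Examples are the Lambert series $\sum_{k\ge1}q^k/(1-q^k)$ and the series $\sum_{p\text{ prime}}q^p$.
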